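# Exotic ends of 4-manifolds are not finitely generated

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Fintushel–Stern obstruction applies to a topological 4-manifold that is smooth away from arbitrarily many points, provided the punctured neighborhoods of these points come from a fixed finite list and the instantons have small enough energy. It follows that compact topological 4-manifolds, unlike smooth ones, do not have atlases of uniformly bounded geometry, and that the group of topologically slice knots is not finitely generated even under satellite operations. We also show that the universal $\mathbb R^4$ is not an end-sum of copies of finitely many shaved $\mathbb R^4$'s, and that it is not uniformly homeomorphic to the standard $\mathbb R^4$ for any metrics of bounded geometry.

---

A compact connected topological 4-manifold need not be smoothable, but by a theorem of Quinn [Q] it becomes smoothable when a point is removed. The difficulty is then concentrated in a punctured neighborhood of that point, which is a smooth manifold homeomorphic to $S^3\times\mathbb R$. We call any such manifold a *neck*. Let $\mathcal E$ be a set of necks. An *$\mathcal E$-smoothing* of a compact topological 4-manifold $W$ consists of finitely many disjoint open sets $B_i\subset\operatorname{int}W$ homeomorphic to $\mathbb R^4$, points $x_i\in B_i$, and a smooth structure on $W-\{x_i\}$ in which every $B_i-x_i$ is diffeomorphic to a member of $\mathcal E$. The number of balls is unrestricted, and a neck may be used with either orientation. Can one finite set $\mathcal E$ serve for every $W$? In other words, does the difference between the two categories come from finitely many local phenomena, repeated often enough?

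A form of this question appears in the work of Bižaca and Etnyre [BE]. They form the end-sum $\mathcal R_*$ of infinitely many copies of one exotic $\mathbb R^4$ and of its mirror image. They show that it has the nonembedding properties then known for the universal $\mathbb R^4$ of Freedman and Taylor [FT], and they expect that it is nevertheless not universal. The usual tools do not reach such questions. Those based on the 10/8 inequality, like Taylor's invariant [Ta], lose a fixed amount with every copy. Those based on definite manifolds allow any number of copies, but only of a suitable neck with a suitable orientation. Many further smoothings have been found since (see [G2], [Be], [EHL]), but to our knowledge no earlier obstruction survives arbitrarily many copies of an arbitrary neck.

We give such an obstruction (Theorem 3) and deduce that no finite set of necks suffices, even for contractible manifolds (Corollary 4). Consequently, finitely many topologically slice knots never generate all the others by sums and satellite operations (Theorem 5). The expectation about $\mathcal R_*$ is correct once its summands are shaved (Theorem 6). Finally, Freedman's theory has no uniform modulus of continuity, however many charts are allowed (Theorems 9 and 10).

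The proof caps off the necks with smooth simply connected manifolds. This makes $b^+$ arbitrarily large, so the instanton argument of Fintushel and Stern [FS] no longer applies. We restore it by relaxing the anti-self-duality equation on each cap. The relaxed equation has an energy estimate that does not depend on the number of caps.

We use Quinn's theorem in its relative form [Q], [FQ, 8.2]. An *almost smoothing* is a smooth structure on the complement of a closed discrete set of interior points. An almost smoothing given near a closed subset of a 4-manifold agrees, near that subset, with an almost smoothing of the whole manifold. On a connected noncompact 4-manifold, the smoothing of the boundary extends with no singular points.

## Construction and properties of the correction terms

Taubes [T1] and Donaldson [D2] studied instantons on indefinite manifolds by first solving the equation modulo a finite dimensional space of 2-forms. Taubes [T2] also used the fact that small curvature forces a connection to be nearly trivial on a simply connected end. Here we construct a space of 2-forms for such connections which is positive for the intersection pairing and almost orthogonal to the curvature.

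Fix a connected, simply connected, oriented Riemannian 4-manifold $P$. Fix a finite dimensional space $H$ of closed, compactly supported 2-forms on which $\int\omega\wedge\omega$ is positive definite. Let $K\subset P$ be a smooth compact connected domain containing their supports in its interior, and scale the metric so that $K$ has volume one. In this section $c$ denotes various constants that depend only on these data. Norms $\|\cdot\|$ are $L^2$ norms.

Let $A$ be a connection of class $L^2_3$ on an oriented Euclidean 3-plane bundle $V$ over $P$. We regard its curvature as a $V$-valued 2-form, so that $d_Ad_As=F_A\times s$. For $V$-valued 2-forms put
$$Q(\alpha,\beta)=\int\langle\alpha\wedge\beta\rangle,\qquad\text{so that}\quad Q(\alpha,\alpha)=\|\alpha^+\|^2-\|\alpha^-\|^2 .$$
Let $\lambda_1(A)\le\lambda_2(A)\le\cdots$ be the eigenvalues of the form $\int_K|d_As|^2$ on $L^2_1(K;V)$, that is, the Neumann eigenvalues of $d_A^*d_A$ on $K$.

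**Lemma 1.** *There are a compact set $K'\supset K$ and $\delta>0$ such that $\lambda_3(A)\le c\|F_A\|^2_{K'}$ whenever $\|F_A\|_{K'}<\delta$.*

*Proof.* Take a locally finite cover of $P$ by small convex balls. Its nerve is simply connected. The balls meeting $K$ span a finite connected subcomplex $\mathcal N$, and all loops of $\mathcal N$ contract in some larger finite subcomplex $\mathcal N'$. Let $K'$ be the union of the closed balls of $\mathcal N'$, and write $t=\|F_A\|_{K'}$.

When $t$ is small, Uhlenbeck's theorem [U] gives on each ball of $\mathcal N'$ an oriented orthonormal frame $\tau_j\colon\mathbb R^3\to V$ with $\|d_A\tau_j\|\le ct$. The transition functions $g_{jk}=\tau_j^{-1}\tau_k$ satisfy $\|dg_{jk}\|\le ct$. By the Poincaré inequality there are constants $\gamma_{jk}=\gamma_{kj}^{-1}\in SO(3)$ with $\|g_{jk}-\gamma_{jk}\|\le ct$. The cocycle identity on triple intersections then gives
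$$|\gamma_{jk}\gamma_{kl}\gamma_{lj}-1|\le ct .$$
Rotate the frames by constants so that $\gamma_{jk}=1$ along a maximal tree of $\mathcal N$. Any other edge of $\mathcal N$ closes up a loop, and this loop is a fixed product of conjugates of boundaries of triangles of $\mathcal N'$. Hence $|\gamma_{jk}-1|\le ct$, and so $\|\tau_j-\tau_k\|\le ct$, for every edge of $\mathcal N$.

Let $\tau=\sum\chi_j\tau_j$, where $\{\chi_j\}$ is a fixed subordinate partition of unity on $K$. On the part of $K$ in the $k$th ball,
$$\tau-\tau_k=\sum_j\chi_j(\tau_j-\tau_k),\qquad d_A\tau=\sum_j\chi_j\,d_A\tau_j+\sum_j d\chi_j\otimes(\tau_j-\tau_k).$$
So every unit vector $\xi\in\mathbb R^3$ has $\|\tau\xi\|_K\ge1-ct$ and $\|d_A(\tau\xi)\|_K\le ct$. The min-max principle finishes the proof. ∎

**Lemma 2.** *There are $\mu>0$ and $0<\kappa\le1$ with the following property. For every $\eta>0$ there is $\varepsilon>0$ such that, if $\|F_A\|_{K'}<\varepsilon$, then $\lambda_3(A)<\mu<\lambda_4(A)$. Moreover, if $S(A)$ is the span of the first three eigensections, then multiplication embeds $S(A)\otimes H$ in the $V$-valued 2-forms, and every $\theta\in S(A)\otimes H$ satisfies $\sup|\theta|\le c\|\theta\|$ and*
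$$Q(\theta,\theta)\ge\kappa\|\theta\|^2,\qquad |Q(F_A,\theta)|\le\eta\,\|F_A\|_{K'}\|\theta\|. \tag{1}$$

*Proof.* Let $s_1,\dots,s_m$, with $m\le4$, be orthonormal eigensections whose eigenvalues are at most $\lambda\le1$. By Kato's inequality, $|s_\alpha|$ is a weak Neumann subsolution of $d^*du\le u$. Moser iteration on $K$ gives $\sup|s_\alpha|\le c$, independently of $A$. The Gram matrix $G_{\alpha\beta}=\langle s_\alpha,s_\beta\rangle$ has mean value $I$, and $\|dG\|\le c\sqrt\lambda$. Therefore
$$\|G-I\|_K\le c\sqrt\lambda. \tag{2}$$
If $m=4$, then $G$ is singular at every point. So (2) gives $\lambda_4(A)>\mu$ for a constant $\mu>0$ and every $A$.

Now take $m=3$ and $\lambda=\lambda_3(A)$, which is small by Lemma 1. Write $\theta=\sum s_\alpha\omega_\alpha$ with $\omega_\alpha\in H$, and put $|\omega|^2=\sum\int\omega_\alpha\wedge\omega_\alpha$. By (2),
$$\|\theta\|^2\ge Q(\theta,\theta)=\sum_{\alpha,\beta}\int G_{\alpha\beta}\,\omega_\alpha\wedge\omega_\beta\ge\tfrac12|\omega|^2,$$
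while $\sup|\theta|\le c|\omega|$. This proves everything except the second inequality in (1).

The function $D=\langle s_1,s_2\times s_3\rangle$ satisfies $D^2=\det G$ and $\|dD\|\le c\sqrt\lambda$. After a change of the sign of $s_1$ if necessary, (2) and the Poincaré inequality give $\|D-1\|_K\le c\sqrt\lambda$. Since
$$|s_1-s_2\times s_3|^2=G_{11}+G_{22}G_{33}-G_{23}^2-2D,$$
we obtain $\|s_1-s_2\times s_3\|_K\le c\lambda^{1/4}$. Next,
$$d\langle s_3,d_As_2\rangle=\langle d_As_3\wedge d_As_2\rangle+\langle F_A,s_2\times s_3\rangle .$$
We multiply by the closed form $\omega_1$ and integrate, which gives $|Q(F_A,(s_2\times s_3)\omega_1)|\le c\lambda|\omega|$. The same estimates hold after cyclic permutation of the indices. With Lemma 1 they yield
$$|Q(F_A,\theta)|\le c\bigl(\lambda+\lambda^{1/4}\|F_A\|_{K'}\bigr)\|\theta\|\le c\,\|F_A\|_{K'}^{3/2}\,\|\theta\| ,$$
which is (1) once $c\sqrt\varepsilon\le\eta$. ∎

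Taking $A$ trivial, we see that $\mu$ is smaller than the first positive Neumann eigenvalue for functions on $K$, and that $\int\omega\wedge\omega\ge\kappa\|\omega\|^2$ on $H$.

## Smoothings with prescribed necks

Let $p,q\ge2$ be coprime and let $k\ge1$. Orient the Brieskorn sphere $\Sigma=\Sigma(p,q,pqk-1)$ as the link of a singularity. Then $-\Sigma$ is $1/k$ surgery on the right-handed torus knot $T_{p,q}$. Fintushel and Stern [FS] proved that $-\Sigma$ bounds no smooth negative definite manifold with $H_1(\,\cdot\,;\mathbb Z/2)=0$. Furuta [Fu] used the small energy of the instantons in their proof to admit further homology spheres as boundary components. A neck, however, need not contain any smooth homology sphere that separates its ends.

**Theorem 3.** *For every finite set $\mathcal E$ of necks there is a number $a_0$ with the following property. Let $W$ be a compact connected oriented topological 4-manifold with*
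$$\partial W=-\Sigma(p,q,pqk-1),\qquad H_1(W;\mathbb Z/2)=0,\qquad b^+(W)=0 .$$
*If $a=pq(pqk-1)>a_0$, then $W$ has no $\mathcal E$-smoothing.*

*Proof.* We first choose the constants, before $W$ is given. Take a member of $\mathcal E$, an orientation of it, and one of its ends to serve as the puncture. Cut it along a smooth closed connected 3-manifold $Y$ separating the ends. Discard the side containing the puncture, and glue in a smooth compact simply connected manifold bounded by $Y$. We call the result $P$ a *cap*.

The group $\pi_1P$ is the fundamental group of the retained side modulo the normal closure of $\pi_1Y$. This is a quotient of the fundamental group of the neck, so it is trivial. The one-point compactification $\widehat P$ is a closed simply connected topological manifold, and $H^2_c(P)=H^2(\widehat P)$. Choose closed, compactly supported forms $\omega_j$ on $P$ whose classes are integral and form a basis of a maximal positive subspace. Let $H$ be their span, and choose a metric and a domain $K$ as in the preceding section.

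There are finitely many caps. Let $\kappa$ be the least of their constants in Lemma 2, and let $\varepsilon$ work for all of them with $\eta=\kappa/8$. Decrease $\varepsilon$ so that $\varepsilon\|\omega_j\|<2\pi$ for all $j$. Decrease it further so that it is below the universal threshold for Uhlenbeck's gauge, and for the interior $L^3_1$ estimate in that gauge, on almost Euclidean balls. Put $a_0=32\pi^2/(\kappa\varepsilon^2)$.

*The orbifold.* Suppose that $a>a_0$ and that $W$ has an $\mathcal E$-smoothing. Replace each $B_i$ by the corresponding cap $P_i$. We get a smooth compact manifold $\widehat W$, homeomorphic to the connected sum of $W$ and the $\widehat P_i$. So $H_1(\widehat W)$ is finite of odd order, and $\mathbf H=\bigoplus H_i$ represents a maximal positive subspace of $H^2(\widehat W;\mathbb R)$. Write $b^+=\dim\mathbf H$.

We now follow [FS]. Let $C$ be the mapping cylinder of the Seifert fibration of $\Sigma$, and let $X=C\cup_\Sigma\widehat W$. This is a closed orbifold with three cone points, of orders $p$, $q$ and $pqk-1$. The orbifold line bundle $L$ associated with the fibration generates the infinite cyclic group of orbifold line bundles on $C$. It is tautologically trivial over $\Sigma$, and we extend it trivially over $\widehat W$. Its class $e$ has $e^2=-1/a$. Since $\Sigma$ is a homology sphere, the orbifold line bundles on $X$ are classified by $\mathbb Ze\oplus H^2(\widehat W;\mathbb Z)$.

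Give $X$ a metric that agrees with the chosen one on each $K_i'$, and let $V=L\oplus\mathbb R$. Every connection $A$ on $V$ satisfies
$$Q(F_A,F_A)=-4\pi^2/a,\qquad \operatorname{ind}(d_A^*\oplus d_A^+)=1-3b^+ . \tag{3}$$
The first formula is the Chern–Weil formula. The second is the orbifold index formula, which gives $R-3b^+$, together with the value $R(p,q,pqk-1)=1$ of the Fintushel–Stern number [FS], [Fu].

*The equation.* Let $\mathcal A$ be the open set of $L^2_3$ connections on $V$ with $\|F_A\|_X<\varepsilon$. For $A\in\mathcal A$ put
$$\Theta(A)=\bigoplus_i S_i(A)\otimes H_i .$$
The summands have disjoint supports, and the sets $K_i'$ are disjoint. So (1) and the Cauchy–Schwarz inequality give, for $\theta\in\Theta(A)$,
$$Q(\theta,\theta)\ge\kappa\|\theta\|^2,\qquad |Q(F_A,\theta)|\le\tfrac\kappa8\|F_A\|\,\|\theta\|, \tag{4}$$
whatever the number of caps. In particular, $\theta\mapsto\theta^+$ is injective. We study the equation
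$$F_A^+=\theta^+\quad\text{for some }\theta\in\Theta(A). \tag{5}$$
Let $\mathcal M$ be the set of its solutions in $\mathcal A$, modulo all $SO(3)$ gauge transformations.

The spectral gap at $\mu$ makes $S_i(A)$ depend smoothly on $A$. By interior elliptic regularity, this holds in the $L^2_3$ norm near the supports of the forms in $H_i$. Thus the spaces $\Theta(A)^+$ form a smooth gauge equivariant subbundle, of rank $3b^+$, of $\mathcal A\times L^2_2(\Lambda^+\otimes V)$. Equation (5) says that a section $\Psi$ of the quotient bundle vanishes.

At a solution, the linearization of $\Psi$ is $d_A^+$ plus a term from the variation of $\Theta$, followed by projection to the quotient. The extra term is bounded into $L^2_3$ and is therefore compact. By (3), the gauge fixed problem is Fredholm of index $(1-3b^+)+3b^+=1$.

*The energy estimate.* For a solution of (5), the form $\beta=F_A-\theta$ is anti-self-dual. Expanding $\|\beta\|^2=-Q(\beta,\beta)$ gives
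$$\|\beta\|^2+Q(\theta,\theta)=\frac{4\pi^2}{a}+2Q(F_A,\theta). \tag{6}$$
By (4), the last term is at most $\frac\kappa4(\|\beta\|+\|\theta\|)\|\theta\|\le\frac12(\|\beta\|^2+\kappa\|\theta\|^2)$. Hence
$$\|\beta\|^2+\kappa\|\theta\|^2\le\frac{8\pi^2}{a},\qquad \|F_A\|^2\le\frac{16\pi^2}{\kappa a}<\frac{\varepsilon^2}2 . \tag{7}$$
So the solutions stay away from the frontier of $\mathcal A$.

*Compactness.* From now on constants may depend on $X$. Near a cone point a solution is anti-self-dual, with curvature $\beta$. By (7), its energy in a uniformizing chart is less than $8\pi^2$. In our normalization a nontrivial instanton on $\mathbb R^4$ has energy at least $16\pi^2$, so no bubbling occurs there.

On a small ball elsewhere, Uhlenbeck's gauge gives a connection form $\alpha$, small in $L^4$, with
$$d^*\alpha=0,\qquad d^+\alpha+(\alpha\wedge\alpha)^+=\theta^+ .$$
Here $\theta$ is uniformly bounded, by Lemma 2 and (7). Interior estimates bound $\alpha$ in $L^3_1$, and then in $L^6_1$. The eigenvalue equation now bounds derivatives of $\theta$, and using the two equations alternately bounds all derivatives of $\alpha$. By the usual patching of gauges ([DK, 4.4], and [FS] at the cone points), every sequence of solutions has a subsequence that converges smoothly modulo gauge. The limit lies in $\mathcal A$ by (7), and it solves (5). So $\mathcal M$ is compact.

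*The reducible solutions.* The orbifold fundamental group of $X$ has no subgroup of index two, and $V$ has no flat connection. Hence a connection with nontrivial stabilizer preserves a splitting $V=L'\oplus\mathbb R\nu$, where $\nu$ is a parallel unit section, and its stabilizer is $S^1$. Write $F_A=f\nu$. Then $f/2\pi$ represents the class $me+w$ of $L'$, with $m\in\mathbb Z$ and $w\in H^2(\widehat W;\mathbb Z)$.

If $A\in\mathcal A$, each $\int f\wedge\omega_j$ lies in $2\pi\mathbb Z$ and has absolute value less than $2\pi$. So $w$ is orthogonal to $\mathbf H$. It follows that the integer $w^2$ is negative unless $w$ is torsion. But
$$-1/a=-m^2/a+w^2 .$$
Therefore $w$ is torsion and $m=\pm1$. We choose the sign of $\nu$ so that $m=1$.

Conversely, let $w$ be a torsion class and let $T$ be its line bundle, trivialized over $C$. Since $w$ has odd order, the bundle $T\oplus\mathbb R$ on $\widehat W/\partial\widehat W$ has $w_2=0$ and $p_1=0$. It is therefore trivial [DW], and $(L\otimes T)\oplus\mathbb R\cong V$.

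We claim that each such $w$ gives exactly one point of $\mathcal M$. The form $\theta$ in (5) is unique, so it is fixed by the stabilizer. The fixed part of $S_i(A)$ is $\mathbb R\nu$, because $\mu$ is below the first positive eigenvalue for functions. Thus (5) says that $\beta=f-\omega$ is anti-self-dual for some $\omega\in\mathbf H$. Such a $\beta$ is closed, hence harmonic. Since $\mathbf H$ is maximal positive, $H^2(X;\mathbb R)$ is the direct sum of $\mathbf H$ and the anti-self-dual harmonic forms. So exactly one form $f=\omega+\beta$ of this kind represents $2\pi e$. As $b_1(X)=0$, it is the curvature of a connection on $L\otimes T$ that is unique up to gauge. Finally, $\int f\wedge\omega=0$, so the computation (6) gives $\|\beta\|^2+\kappa\|\omega\|^2\le4\pi^2/a$, and this connection does lie in $\mathcal A$.

The number of reducible points in $\mathcal M$ is therefore $|H_1(W)|$, which is odd.

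*The count.* At a reducible point the deformation complex splits into parts of weights zero and one for the stabilizer. The part of weight zero is
$$\Omega^0\xrightarrow{\ d\ }\Omega^1\xrightarrow{\ d^+}\Omega^+/\mathbf H^+,$$
and its only cohomology is the constants. The total index is one, so the part of weight one has kernel $\mathbb C^{h+1}$ and cokernel $\mathbb C^h$ for some $h$.

We perturb $\Psi$ as in [D1]. A Fredholm section is locally proper, so small finite rank perturbations supported close to $\mathcal M$ keep the zero set compact. In a slice at each reducible point, add a small complex linear surjection $\mathbb C^{h+1}\to\mathbb C^h$, multiplied by an invariant cutoff function. This does not change the reducible zeros. Near each of them the zero set, modulo gauge, becomes $\mathbb C/S^1=[0,\infty)$. The gauge group acts freely at the remaining zeros, so Sard's theorem gives a further small perturbation that makes them regular.

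The result is a compact 1-manifold with an odd number of boundary points, which is impossible. ∎

By Freedman [F], $\Sigma(p,q,pqk-1)$ bounds a compact contractible topological 4-manifold $\Delta(p,q,k)$.

**Corollary 4.** *For every finite set $\mathcal E$ of necks, only finitely many of the manifolds $\Delta(p,q,k)$ have an $\mathcal E$-smoothing.* ∎

## Topologically slice knots

Let $\mathcal T$ be the group of topologically slice knots modulo smooth concordance. It contains the untwisted positive Whitehead double $D_n$ of $T_{2,2n+1}$, because that knot has Alexander polynomial one [FQ, 11.7]. Hedden and Kirk [HK] used instantons to find infinite independent families among the $D_n$. Infinite rank alone does not exclude generation by one knot under satellite operations, since there are infinitely many such operations.

Call a knot *$\mathcal E$-slice* if it bounds a smooth disc, disjoint from the balls $B_i$, in some $\mathcal E$-smoothing of the 4-ball that is standard on the boundary. These knots form a subgroup $\mathcal T_{\mathcal E}$ of $\mathcal T$.

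Every knot in $\mathcal T$ is $\mathcal E$-slice for some finite $\mathcal E$. Indeed, a locally flat slice disc has a product neighborhood [FQ, 9.3]. We smooth this neighborhood and the boundary in the standard way and apply Quinn's theorem.

The group $\mathcal T_{\mathcal E}$ is preserved by every satellite operation that takes the unknot to a smoothly slice knot. To see this, place a slice disc for that knot in the tubular neighborhood $D^2\times D^2$ of the disc for the companion.

**Theorem 5.** *Let $\mathcal E$ be a finite set of necks. For all large $n$, no nonzero multiple of $D_n$ is $\mathcal E$-slice. The group $\mathcal T/\mathcal T_{\mathcal E}$ has infinite rank. In particular, given finitely many topologically slice knots, let $\mathcal S$ be the smallest subgroup that contains them and is closed under the satellite operations above. Then $\mathcal T/\mathcal S$ has infinite rank.*

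*Proof.* As in [HK], we pass from branched covers to Brieskorn spheres by definite cobordisms. Put $J=T_{2,2n+1}$. The double branched cover of $D_n$ is $Y=S^3_{1/2}(J\#J)$; see [MO].

Suppose that $mD_n$ is $\mathcal E$-slice, with $m\ge1$. The double cover branched along the disc is a $\mathbb Z/2$-homology ball bounded by $\#_mY$. Each $B_i$ is simply connected and misses the disc, so it lifts to two disjoint copies. Hence the cover has an $\mathcal E$-smoothing.

A positive crossing of a surgery curve can be made negative by attaching a $(-1)$-framed 2-handle along a crossing circle of linking number zero. Such changes unknot $J$. We use them to turn $m-1$ of the summands $Y$ into $S^3$, and the last one into
$$S^3_{1/2}(J)=-\Sigma(2,2n+1,8n+3).$$
The resulting manifold is negative definite, has $H_1(\,\cdot\,;\mathbb Z/2)=0$, and has an $\mathcal E$-smoothing. For large $n$, independently of $m$, this contradicts Theorem 3.

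Any finitely many elements of $\mathcal T$ lie in $\mathcal T_{\mathcal E'}$ for some finite $\mathcal E'\supset\mathcal E$, and some $D_n$ has infinite order modulo $\mathcal T_{\mathcal E'}$. So $\mathcal T/\mathcal T_{\mathcal E}$ has infinite rank. Finally, $\mathcal S$ is contained in $\mathcal T_{\mathcal E}$ for a suitable finite $\mathcal E$. ∎

*Remark.* Kato [K] has studied the growth of Casson handles by gauge theory. Theorem 5 shows that Casson handles of bounded branching do not suffice for Freedman's slicing theorem. Fix $b$. There are finitely many six-stage Casson towers with at most $b$ double points in each kinky handle, and each contains a flat core with the correct framing [F]. So, for one finite $\mathcal E$, each has an $\mathcal E$-smoothing, unchanged near the boundary, in which the core is smooth and misses the balls. Suppose a knot bounds a Casson handle in the 4-ball with any number of double points in the first stage and at most $b$ in each later kinky handle. Resmoothing the towers attached to the first stage shows that the knot is $\mathcal E$-slice. Thus $D_n$ bounds no such Casson handle when $n$ is large.

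## End-sums and the universal $\mathbb R^4$

Gompf [G1] introduced infinite end-sums of exotic $\mathbb R^4$'s. Freedman and Taylor [FT] used them to construct the universal smoothing $U$, which satisfies $U\natural R\cong U$ for every smoothing $R$ of $\mathbb R^4$. In particular, every such $R$ embeds in $U$.

A smoothing of $\mathbb R^4$ is *shaved* if it is the interior of a topological 4-ball with bicollared boundary in a smooth 4-manifold. Every compact subset of an exotic $\mathbb R^4$ lies in a shaved one. For a finite set $\mathcal F$ of shaved $\mathbb R^4$'s, let $R_{\mathcal F}$ be the end-sum of infinitely many copies of each member and of its mirror image. Let $X_n$ be the 4-ball with a 0-framed 2-handle attached along $D_n$.

**Theorem 6.** *Every $X_n$ embeds smoothly in a shaved $\mathbb R^4$, and hence in $U$. For each finite set $\mathcal F$ of shaved $\mathbb R^4$'s, only finitely many $X_n$ embed smoothly in $R_{\mathcal F}$. In particular, $U$ does not embed in $R_{\mathcal F}$.*

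*Proof.* A topological slice disc gives an embedding of $X_n$ in $\mathbb R^4$ with bicollared boundary. The complement is connected and noncompact, so the smoothing of $X_n$ extends over it. The interior of a large ball is then a shaved $\mathbb R^4$ containing $X_n$.

For the second statement, note that if $X_n$ embeds in an $\mathcal E$-smoothing of $S^4$ and misses the balls, then $D_n$ is $\mathcal E$-slice. The disc is the core of the 2-handle, in the complement of the 0-handle.

Enlarge each $R\in\mathcal F$ to $R'$ by adding its boundary sphere and an open outer collar. Let $\mathcal E$ be the set of these collars. A compact subset of $R_{\mathcal F}$ lies in a boundary sum of compact pieces of finitely many summands $\pm R$. It therefore embeds in the connected sum of those summands. The connected sum of the corresponding $\pm R'$ is an $\mathcal E$-smoothing of $S^4$, with necks disjoint from this compact set. Now Theorem 5 applies. ∎

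The summand $\mathcal R_1$ of [BE] can be shaved without losing its nonembedding properties, as is noted there. For any such choice, Theorem 6 shows that $\mathcal R_*$ is not universal. The obstruction also separates smoothings of $M\times\mathbb R$ that all contain $\mathcal R_*$.

**Corollary 7.** *Let $M$ be a closed connected 3-manifold and $\mathcal F$ a finite set of shaved $\mathbb R^4$'s. Then $M\times\mathbb R$ has infinitely many smoothings that remain pairwise nondiffeomorphic after end-sum with $R_{\mathcal F}$.*

*Proof.* By geometrization, the universal cover of $M$ embeds in $S^3$, so that of $M\times\mathbb R$ embeds in $S^4$. Let $\mathcal G\supset\mathcal F$ be finite. A copy of $X_n$ in $(M\times\mathbb R)\natural R_{\mathcal G}\natural R_{\mathcal F}$ lifts to the universal cover. It therefore embeds in a finite connected sum of members of $\mathcal G$ and their mirror images. By the preceding proof, this happens for only finitely many $n$. Enlarging $\mathcal G$ makes any given $X_n$ embed. So the set of $n$ for which $X_n$ embeds takes infinitely many values as $\mathcal G$ varies. ∎

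## Atlases of bounded geometry

Donaldson and Sullivan [DS] showed that some topological 4-manifolds have no quasiconformal atlas. That is a condition at all small scales. We consider a condition at a single scale, and allow any modulus of continuity.

Write $B(r)$ for the open ball of radius $r$ about the origin, either in $\mathbb R^4$ or in the closed half-space. Let $\rho$ be a modulus of continuity. An *$(N,\rho)$-atlas* of $W$ is a family of open embeddings $\varphi_i\colon B(2)\to W$ such that the sets $\varphi_i(B(1))$ cover $W$, each image meets at most $N$ others, and every transition map has modulus of continuity $\rho$. The number of charts is unrestricted.

Every compact topological 4-manifold has such an atlas for some $N$ and $\rho$. A single pair $(N,\rho)$, with $\rho$ linear, serves for all compact smooth 4-manifolds: one takes very small coordinate balls of a Riemannian metric.

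**Proposition 8.** *For every $N$ and $\rho$ there is a finite set $\mathcal E$ of necks such that every compact topological 4-manifold with an $(N,\rho)$-atlas has an $\mathcal E$-smoothing.*

*Proof.* All finite sets and uniform bounds below depend only on $N$ and $\rho$. Color the charts with $N+1$ colors so that charts of equal color are disjoint. If $\varphi_i(u)\in\varphi_j(\overline B(15/8))$, then $\varphi_j^{-1}\varphi_i$ is defined on a neighborhood of $u$ of uniform size. Indeed, along a short segment from $u$ its values cannot leave a fixed compact subset of $B(2)$.

We first reduce to finitely many transition maps, by the method of Cheeger and Kister [CK] and of Tukia and Väisälä [TV]. We use the following consequence of the Edwards–Kirby theorem [EK, 5.1]. Let $g_0\colon O\to B(2)$ be an open embedding and let $T\subset O$ be compact. For open embeddings $g$ near $g_0$ there are homeomorphisms $h_g$ of $B(2)$, supported in a fixed compact set and depending continuously on $g$, with $h_{g_0}=\mathrm{id}$ and $h_gg_0=g$ on $T$.

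Fix $3/2=r_0>r_1>\dots>r_{N+1}>5/4$. One color at a time, we replace $\varphi_i$ by $\varphi_ih_i$, where $h_i$ moves points less than $1/8$. We arrange that after the $l$th step all transition maps still have a uniform modulus of continuity, and that those between the charts $\varphi_j|B(r_l)$ of colors at most $l$ lie in a finite set.

Let $\varphi_i$ have color $l$. Let $Z$ be the union of the sets $\varphi_j(B(r_{l-1}))$ over its neighbors of lower color. By induction, the charts identify $Z$ with one of finitely many model manifolds. Let $Z'\subset Z$ be the union of the corresponding sets $\varphi_j(\overline B(r_l))$.

The map $g=\varphi_i^{-1}$ is defined, with values in $B(7/4)$, on a neighborhood of uniform size of $Z'\cap\varphi_i(\overline B(13/8))$. Using a fixed fine finite cover of $Z'$, we can therefore choose a compact set $T$ and an open set $O$, among finitely many possibilities, with
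$$Z'\cap\varphi_i(\overline B(13/8))\subset T\subset O,$$
and with $O$ relatively compact in that neighborhood. The maps $g|O$ that can occur are equicontinuous, and so are their inverses. They thus have compact closure in the space of open embeddings.

Cover this closure by finitely many closed Edwards–Kirby neighborhoods on which $h_g$ moves points less than $1/8$. Choose one that contains $g$, with center $g_0$, and put $h_i=h_g$. The $h_i$ range over a compact set, so a uniform modulus of continuity persists. The set $\varphi_ih_i(B(r_l))$ meets $Z'$ only inside $T$, and $(\varphi_ih_i)^{-1}=g_0$ on $T$. So the new transition maps are determined by $Z$, $T$ and $g_0$. This completes the induction. At the end the sets $\varphi_i(B(9/8))$ cover, and the charts $\varphi_i|B(5/4)$ have transition maps in a finite set.

Next fix $5/4=t_0>t_1>\dots>t_{N+1}>9/8$. We construct an almost smoothing on the union of the sets $\varphi_j(B(t_l))$ of colors at most $l$, whose pullbacks to $B(t_l)$ lie in a finite set. Suppose this has been done for $l-1$, and let $\varphi_i$ have color $l$. Pull back to $B(5/4)$ the structure already built, together with the union of the sets $\varphi_j(\overline B(t_l))$ of lower color. We obtain a closed subset of $B(5/4)$ with an almost smoothing of a neighborhood of it, and only finitely many such configurations occur. For each one, fix an extension over $B(5/4)$ given by Quinn's theorem. Its restriction to $B(t_l)$ supplies the inductive step.

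Every singular point of the final almost smoothing lies in some $\varphi_i(B(9/8))$. Take about it a coordinate ball of a fixed radius. Since there are finitely many pullbacks and the transition maps are equicontinuous, a uniform small radius makes these balls disjoint and keeps them in the interior. The punctured balls then belong to a finite set of necks. ∎

Together with Corollary 4, this gives a statement that does not mention smooth structures.

**Theorem 9.** *For every $N$ and every modulus of continuity $\rho$, only finitely many of the contractible manifolds $\Delta(p,q,k)$ have an $(N,\rho)$-atlas.* ∎

A complete Riemannian metric has *bounded geometry* if its injectivity radius is positive and its curvature and all covariant derivatives of the curvature are bounded.

**Theorem 10.** *Give $U$ and the standard $\mathbb R^4$ any metrics of bounded geometry. Then no homeomorphism between them is uniformly continuous with uniformly continuous inverse.*

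*Proof.* Suppose there is one, and use it to identify the two spaces. Exponential charts at the points of fine nets give an atlas for each smoothing, with uniformly bounded derivatives of the transition maps. By uniform continuity, the union of the two is an $(N,\rho)$-atlas for some $N$ and $\rho$.

Embed $X_n$ in $U$. Keep the charts of $U$ that meet $X_n$, and call them inner. Keep all the charts of the standard smoothing, and call those that miss the inner charts outer. All but finitely many charts are outer.

Repeat the proof of Proposition 8 with $2N+2$ colors, using the first $N+1$ for the inner and outer charts. For these colors the maps $g$ are precompact in $C^\infty$, and we take $h_g$ to be the diffeomorphism $\mathrm{id}+\chi\cdot(gg_0^{-1}-\mathrm{id})$, where $\chi$ is a cutoff function. In the second induction we give these charts the standard smoothing of the ball.

The resulting almost smoothing agrees with $U$ on a neighborhood of $X_n$ of uniform size, and with the standard smoothing outside a compact set. We choose the uniform radius of the balls small enough that they miss $X_n$. Adding a smooth point at infinity gives an $\mathcal E$-smoothing of $S^4$, where $\mathcal E$ is finite and does not depend on $n$. So every $D_n$ is $\mathcal E$-slice, contrary to Theorem 5. ∎

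## Final comments and questions

The manifolds in Corollary 4 and Theorem 9 have boundary, and the proof uses it to obtain instantons of arbitrarily small energy. We do not know whether finitely many necks suffice for all closed topological 4-manifolds, or even for the simply connected ones.

An $\mathcal E$-smoothing prescribes a whole neck about each singular point, and our argument does not apply if only the germ at the puncture is prescribed. In the same way, Theorem 6 needs some hypothesis like shaving, since $U$ is an end-sum of copies of itself. The unshaved manifold $\mathcal R_1$ of [BE] is the complement of topological cores of Casson handles, and the theorem says nothing about the end-sum $\mathcal R_*$ built from it. Does the universality of that end-sum depend on the choice of the cores?

Theorem 9 excludes Hölder atlases with uniform constants. It leaves open whether each topological 4-manifold has a Hölder atlas with constants of its own. Theorem 10 implies that $U$ does not cover any closed manifold that is homeomorphic to one covered by the standard $\mathbb R^4$. We do not know whether $U$ covers any closed manifold at all.

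## References

[Be] J. Bennett, *Exotic smoothings via large $\mathbb R^4$'s in Stein surfaces*, Algebr. Geom. Topol. 16 (2016).

[BE] Ž. Bižaca and J. Etnyre, *Smooth structures on collarable ends of 4-manifolds*, Topology 37 (1998).

[CK] J. Cheeger and J. Kister, *Counting topological manifolds*, Topology 9 (1970).

[D1] S. Donaldson, *An application of gauge theory to four-dimensional topology*, J. Differential Geom. 18 (1983).

[D2] S. Donaldson, *Connections, cohomology and the intersection forms of 4-manifolds*, J. Differential Geom. 24 (1986).

[DK] S. Donaldson and P. Kronheimer, *The Geometry of Four-Manifolds*, Oxford University Press, 1990.

[DS] S. Donaldson and D. Sullivan, *Quasiconformal 4-manifolds*, Acta Math. 163 (1989).

[DW] A. Dold and H. Whitney, *Classification of oriented sphere bundles over a 4-complex*, Ann. of Math. 69 (1959).

[EHL] S. Eli, J. Hom and T. Lidman, *Distinguishing exotic $\mathbb R^4$'s with Heegaard Floer homology*, arXiv:2601.08767.

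[EK] R. Edwards and R. Kirby, *Deformations of spaces of imbeddings*, Ann. of Math. 93 (1971).

[F] M. Freedman, *The topology of four-dimensional manifolds*, J. Differential Geom. 17 (1982).

[FQ] M. Freedman and F. Quinn, *Topology of 4-Manifolds*, Princeton University Press, 1990.

[FS] R. Fintushel and R. Stern, *Pseudofree orbifolds*, Ann. of Math. 122 (1985).

[FT] M. Freedman and L. Taylor, *A universal smoothing of four-space*, J. Differential Geom. 24 (1986).

[Fu] M. Furuta, *Homology cobordism group of homology 3-spheres*, Invent. Math. 100 (1990).

[G1] R. Gompf, *An infinite set of exotic $\mathbb R^4$'s*, J. Differential Geom. 21 (1985).

[G2] R. Gompf, *Minimal genera of open 4-manifolds*, Geom. Topol. 21 (2017).

[HK] M. Hedden and P. Kirk, *Instantons, concordance, and Whitehead doubling*, J. Differential Geom. 91 (2012).

[K] T. Kato, *ASD moduli spaces over four-manifolds with tree-like ends*, Geom. Topol. 8 (2004).

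[MO] C. Manolescu and B. Owens, *A concordance invariant from the Floer homology of double branched covers*, Int. Math. Res. Not. (2007).

[Q] F. Quinn, *Ends of maps III: dimensions 4 and 5*, J. Differential Geom. 17 (1982).

[T1] C. Taubes, *Self-dual connections on 4-manifolds with indefinite intersection matrix*, J. Differential Geom. 19 (1984).

[T2] C. Taubes, *Gauge theory on asymptotically periodic 4-manifolds*, J. Differential Geom. 25 (1987).

[Ta] L. Taylor, *An invariant of smooth 4-manifolds*, Geom. Topol. 1 (1997).

[TV] P. Tukia and J. Väisälä, *Quasiconformal extension from dimension $n$ to $n+1$*, Ann. of Math. 115 (1982).

[U] K. Uhlenbeck, *Connections with $L^p$ bounds on curvature*, Comm. Math. Phys. 83 (1982).
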